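# Torsion points of a given order on subvarieties of abelian varieties over finite fields

Claude

*Autonomous unpublished manuscript*

## Introduction

Raynaud [R] proved that, in characteristic zero, torsion points are not Zariski dense in a subvariety $X$ of an abelian variety $A$ unless $X$ is a translate of an abelian subvariety. So if $X$ has dimension $d$ and is not such a translate, the Bézout bound $O(n^{2d})$ for the number of points of $X\cap A[n]$ improves to $O(n^{2d-2})$. Over $\bar{\mathbf F}_p$ all points are torsion and Raynaud's theorem fails. Boxall [Bo] obtained a substitute for orders composed of a fixed finite set of primes, but for general $n$ we know of no earlier improvement on the Bézout bound.

Silverman [Si] met the first case of this problem, that of a curve in the square of an elliptic curve, in studying common divisors of elliptic divisibility sequences with constant $j$-invariant. He proved a lower bound of order $n$ for infinitely many $n$ prime to $p$, and left open whether the order $n^2$ is reached.

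We determine, in every dimension, when the Bézout bound has the right order. Over $\bar{\mathbf F}_p$ it is attained infinitely often, up to a constant, exactly when $X$ modulo its stabilizer lies in a translate of a supersingular abelian variety. For every other $X$ there is $\delta>0$ such that $X\cap A[n]$ has $O(n^{2d-\delta})$ points for all $n$ (Theorem 3). In particular, in Silverman's problem the order $n^2$ is reached for supersingular curves and only for them (Theorem 4). We make no attempt to optimize $\delta$, and we do not treat nonconstant $j$-invariants.

The proof starts with Stepanov's method, which was applied to curves in tori, for $p$ large compared with $n$, in [GV], [HK] and [CZ]. Here $p$ is fixed and the auxiliary function can vanish identically. A Frobenius descent shows that this forces $n$ to be a short combination of powers of an eigenvalue of Frobenius. Baker's theorem then excludes all eigenvalues except the supersingular ones.

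## 1. General set up

Until Section 6, the ground field is $k=\bar{\mathbf F}_p$. Varieties are reduced and irreducible, and subvarieties are closed. We write $\operatorname{ht}$ for the absolute logarithmic height of an algebraic number.

Let $A$ be an abelian variety of dimension $g$ and $X\subset A$ a subvariety of dimension $d$. For $n\ge1$ and $b\in A(k)$ put
$$Z_n(X,b)=\{Q\in X(k): nQ=b\}.$$
Let $H_X$ be the largest abelian subvariety with $X+H_X=X$. We call $X$ *special* if $X/H_X$ lies in a translate of a supersingular abelian subvariety of $A/H_X$. The zero variety counts as supersingular, so translates of abelian subvarieties are special. Recall that an abelian variety over $\mathbf F_q$ is supersingular if and only if each eigenvalue of its Frobenius is $\sqrt q$ times a root of unity.

To bound $\#Z_n(X,b)$ uniformly in $b$, we may translate $X$ and shrink $A$. So from now until the end of Section 3 we assume that $d\geq 1$, that $0\in X$, and that $X$ generates $A$.

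Choose a field of definition $\mathbf F_q$ for $A$, and let $F$ be the Frobenius endomorphism. Its minimal polynomial $\Phi$ is squarefree, and its complex roots have absolute value $\sqrt q$. Replacing $q$ by a power, we assume that $q$ is a square, that $q\ge 2^{g+1}$, and that $\alpha/\bar\alpha=\alpha^2/q$ is not a root of unity for any root $\alpha\ne\sqrt q$ of $\Phi$.

Put $R=\mathbf Z[F]\subset\operatorname{End}A$. An element $z\in R$ has a value $z(\alpha)$ at each root $\alpha$, and $\|z\|=\max_\alpha|z(\alpha)|$ defines a norm on $R\otimes\mathbf R$. Put $A_\alpha=\Psi(F)A$, where $\Psi$ is $\Phi$ divided by the minimal polynomial of $\alpha$. Then $A$ is the sum of the $A_\alpha$, and $z$ acts on $A_\alpha$ as an isogeny if $z(\alpha)\ne0$. Moreover $A_\alpha$ is supersingular exactly when $\alpha=\sqrt q$.

Fix a very ample line bundle $L$ on $A$ defined over $\mathbf F_q$, so that $F^*L\cong L^q$. Fix also a very ample bundle $L_\alpha$ on each $A/A_\alpha$. Replacing $L$ by a power, we assume that the product of $L$ with the pullback of each $L_\alpha^{-1}$ is generated by global sections. Degrees in $A$ are taken with respect to $L$. Implied constants depend only on $A$, $X$ and these choices.

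**Lemma 1.** *If $Y$ is an effective cycle of dimension $e$ on $A$, then*
$$\sum_{nQ=b}\operatorname{mult}_QY\le n^{2e}\deg Y.$$

*Proof:* Pull back by $[n]$ the hyperplane sections through $b$. The resulting divisors are numerically equivalent to $n^2L$, and their base locus is the finite set $[n]^{-1}(b)$. Intersect $Y$ successively with $e$ general such divisors. Each intersection is proper and does not lower the multiplicity at a base point. The result is an effective zero-cycle of degree $n^{2e}\deg Y$. $\diamondsuit$

## 2. Subvarieties containing a graph

For $x\in R$, consider the subvarieties of $X\times A$ given by
$$\Gamma_x=\{(P,xP):P\in X\},\qquad \Gamma_x+A_\alpha=\{(P,xP+y):P\in X,\ y\in A_\alpha\}.$$
Let $L_1,L_2$ be the classes of the pullbacks of $L$ from the two factors. Degrees in $X\times A$ are taken with respect to $L_1+L_2$.

The following statement is a quantitative relative of the Mordell–Lang theorem of Moosa and Scanlon [MS]. Descent by Frobenius was used for such problems in [AV] and, with effective bounds for tori, in [DM]. Expansions in base $F$ were used in [BM].

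**Theorem 1.** *Let $\alpha$ be a root of $\Phi$, let $n\ge1$, and let $W\subset X\times A$ be a subvariety which contains $\Gamma_n$ but not $\Gamma_n+A_\alpha$. Then*
$$n=\sum_{i=0}^{g}c_i\alpha^{l_i}$$
*for some integers $l_i\ge0$ and some $c_i\in\mathbf Q(\alpha)$ with $\operatorname{ht}(c_i)\ll\log(2\deg W)$.*

We need two lemmas. By a *family* we mean a subvariety $W\subsetneq X\times A$ which projects onto $X$. Write $\dim W=d+m$, so that $0\le m\le g-1$. For $z\in R$, let $\psi_z(P,y)=y-zP$, and define
$$w(W)=L_1^d\cdot L_2^m\cdot W,\qquad h_W(z)=L_1^{d-1}\cdot(\psi_z^*L)^{m+1}\cdot W,\qquad h(W)=h_W(0).$$
The positive integer $w(W)$ is $\deg X$ times the degree of the generic fibre of $W\to X$. It is therefore unchanged by the automorphisms $(P,y)\mapsto(P,y-zP)$.

**Lemma 2.** *For every family $W$,*
$$w(W)+h(W)\le\deg W\ll\bigl(w(W)+h(W)\bigr)^d.\tag{1}$$
*The function $h_W$ is a polynomial of degree at most two on $R$, and*
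$$0\le h_W(z)\le 2^g h(W)+O\bigl(\|z\|^2w(W)\bigr).\tag{2}$$

*Proof:* Put $h_j=L_1^{d-j}\cdot L_2^{m+j}\cdot W\geq 0$. Intersection numbers on $W$ involving $L_1^{d+1}$ vanish, so
$$\deg W=\sum_{j=0}^d\binom{d+m}{d-j}h_j.$$
The Khovanskii–Teissier inequalities for nef classes [La, §1.6] give $h_0^{j-1}h_j\le h_1^j$ for $1\le j\le d$. Since $h_0=w(W)\ge1$ and $h_1=h(W)$, this proves (1).

By the theorem of the cube, the numerical class of $\psi_z^*L$ is a quadratic polynomial in $z$. Hence $h_W$ is a polynomial. The same theorem gives
$$\psi_z^*L+\psi_{-z}^*L\equiv 2L_2+2\,\mathrm{pr}_1^*z^*L,$$
and both classes on the left are nef. Since $z^*L$ is quadratic in $z$ and $L$ is ample, $c\|z\|^2L-z^*L$ is nef for a constant $c$. Therefore
$$0\le h_W(z)\le L_1^{d-1}\cdot(2L_2+2c\|z\|^2L_1)^{m+1}\cdot W=2^{m+1}\bigl(h(W)+(m+1)c\|z\|^2w(W)\bigr).$$
This proves (2), which in turn shows that $h_W$ has degree at most two. $\diamondsuit$

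We extend $h_W$ as a polynomial to $R\otimes\mathbf Q$.

**Lemma 3.** *Let $x\in R$, and let $W$ be a family containing $\Gamma_x$ but not $\Gamma_x+A_\alpha$. Then $h_W$ attains a minimum on $R\otimes\mathbf Q$, and $z(\alpha)$ has the same value $\mu(W)$ at all points $z$ where it does so. Moreover,*
$$\operatorname{ht}(\mu(W))\ll\log(2\deg W).$$

*Proof:* Since $h_W\ge0$ on $R$, its quadratic part is positive semidefinite, and its linear part vanishes on the null space $N\subset R\otimes\mathbf Q$ of the quadratic part. So the critical points of $h_W$ form a nonempty coset of $N$, and they are its minima.

The values of $h_W$ on $R$ are integers. By (1), (2) and interpolation, its coefficients in a fixed basis of $R$ lie in $\frac12\mathbf Z$ and have size $O(\deg W)$. Cramer's rule gives a critical point whose coordinates have height $O(\log(2\deg W))$. It remains to show that $z(\alpha)=0$ for $z\in N\cap R$.

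For such a $z$ and $t\in\mathbf Z$, let $W_t$ be the image of $W$ under $(P,y)\mapsto(P,y-tzP)$. Then $w(W_t)=w(W)$ and $h(W_t)=h_W(tz)=h(W)$. By (1), the $W_t$ have bounded degree. They are all defined over one finite field, so there are only finitely many of them. Hence $W_t=W$ for some $t\ne0$.

Let $K=k(X)$, and let $\eta\in A(K)$ be the generic point of $X$. The generic fibre of $W$ contains $x\eta+\mathbf Z\,tz\eta$. Let $B$ be the identity component of the Zariski closure of $\mathbf Z\,tz\eta$ over $\bar K$. Like every abelian subvariety of $A_{\bar K}$, it is defined over $k$. A nonzero multiple of $z\eta$ lies in $B$, and $X$ generates $A$, so $zA\subset B$. If $z(\alpha)\ne0$, then $A_\alpha\subset B$, and $W$ contains $\Gamma_x+A_\alpha$, contrary to hypothesis. $\diamondsuit$

*Proof of Theorem 1:* Since $R=\mathbf Z+FR$ and $\Phi(0)\in FR$, we can write successively
$$x_0=n,\qquad x_j=e_j+Fx_{j+1},$$
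with $x_j\in R$ and integers $0\le e_j<|\Phi(0)|$. We have $\|x_{j+1}\|\le(\|x_j\|+|\Phi(0)|)/2$. So we can choose $J$ with $\|x_J\|\le2|\Phi(0)|$, and then $x_J$ lies in a fixed finite set.

We construct families $W_0=W,W_1,\dots,W_J$ such that $W_j$ contains $\Gamma_{x_j}$ but not $\Gamma_{x_j}+A_\alpha$. The morphism
$$\varphi_j(P,y)=(P,e_jP+Fy)$$
is a finite homeomorphism of $X\times A$. It takes $\Gamma_{x_{j+1}}$ onto $\Gamma_{x_j}$, and $\Gamma_{x_{j+1}}+A_\alpha$ onto $\Gamma_{x_j}+A_\alpha$. Hence $V=\varphi_j^{-1}(W_j)_{\rm red}$ is a family containing $\Gamma_{x_{j+1}}$ but not $\Gamma_{x_{j+1}}+A_\alpha$.

If $\Gamma_{x_{j+1}}$ is not contained in the singular locus of $V$, call $j$ *regular* and put $W_{j+1}=V$.

Otherwise, choose a hypersurface of degree less than $\deg V$, in the ambient projective space, which contains the singular locus of $V$ but not $V$. To obtain one, project $V$ finitely and birationally onto a hypersurface and take a nonzero partial derivative of its equation. Let $W_{j+1}$ be a component of the intersection with $V$ that contains $\Gamma_{x_{j+1}}$. Then $\deg W_{j+1}\le(\deg V)^2$. The dimension has dropped, so at most $g-1$ indices are not regular.

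We next bound the degrees. Let $\dim W_j=d+m$, and let $\nu$ be the degree of $V\to W_j$. Since $\psi_{e_j+Fz}\circ\varphi_j=F\circ\psi_z$ and $F^*L\cong L^q$, the projection formula gives
$$q^m w(V)=\nu\,w(W_j),\qquad q^{m+1}h_V(z)=\nu\,h_{W_j}(e_j+Fz).\tag{3}$$
The subfield $k(W_j)$ of $k(V)$ contains $K=k(X)$ and the affine coordinates of $Fy$, so it contains $K\cdot k(V)^q$. In particular, $\nu\le q^{d+m}$. Thus for an index which is not regular, (1), (2) and (3) give
$$w(W_{j+1})+h(W_{j+1})\ll\bigl(w(W_j)+h(W_j)\bigr)^{2d}.$$

If $j$ is regular, the graph gives a regular $K$-rational point of the generic fibre of $V\to X$. Such a point is smooth over $K$. Hence $k(V)/K$ is separably generated of transcendence degree $m$, and
$$\nu\le[k(V):K\cdot k(V)^q]=q^m.$$
Since $q\ge2^{g+1}$, we get from (2) and (3) that
$$w(W_{j+1})\le w(W_j),\qquad h(W_{j+1})\le\tfrac12h(W_j)+O(w(W_j)).$$
So along a run of regular indices, however long, $w+h$ grows by at most a constant factor. Combining the two cases with (1), we conclude that
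$$\log(2\deg W_j)\ll\log(2\deg W)\qquad(0\le j\le J).$$

By Lemma 3, the numbers $\mu_j=\mu(W_j)$ and $r_j=\mu_j-e_j-\alpha\mu_{j+1}$ have height $O(\log(2\deg W))$. If $j$ is regular, (3) shows that the bijection $z\mapsto e_j+Fz$ of $R\otimes\mathbf Q$ carries the minima of $h_{W_{j+1}}$ to those of $h_{W_j}$. Hence $r_j=0$ for regular $j$. Finally,
$$n=\sum_{j<J}e_j\alpha^j+x_J(\alpha)\alpha^J=\mu_0-\sum_{j<J}r_j\alpha^j+\bigl(x_J(\alpha)-\mu_J\bigr)\alpha^J,$$
and at most $g+1$ terms on the right are nonzero. $\diamondsuit$

## 3. Fibres of multiplication by $n$

When $Z_n(X,b)$ is nearly as large as Lemma 1 permits, Stepanov's method supplies a variety of small degree to which Theorem 1 applies.

**Theorem 2.** *Let $\alpha$ be a root of $\Phi$ with $X+A_\alpha\ne X$. Suppose that $\#Z_n(X,b)\ge n^{2d}/T$ for an integer $T\ge2$. Then*
$$n=\sum_{i=0}^g c_i\alpha^{l_i}$$
*for some integers $l_i\ge0$ and some $c_i\in\mathbf Q(\alpha)$ with $\operatorname{ht}(c_i)\ll\log T$.*

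*Proof:* We may assume that $n$ exceeds any fixed power of $T$, since otherwise the single term $c_0=n$ will do.

Let $\rho:A\to A'=A/A_\alpha$ be the quotient map. Put $X'=\rho(X)$, $d'=\dim X'$ and $r=\dim A_\alpha$. Then
$$d'+r=\dim(X+A_\alpha)\ge d+1.$$
Fix a dense open subset $U\subset X$ on which $X$ is smooth and the fibres of $\rho|_X$ have dimension $d-d'$. Put $Z=Z_n(X,b)\cap U$. By Lemma 1, we have discarded $O(n^{2d-2})$ points, so
$$\#Z\ge n^{2d}/(2T).\tag{4}$$

*Choice of coordinates.* The variety $nX'-\rho(b)$ has dimension $d'$ and contains $0$. Choose $d'$ hyperplane sections of $A'$, for the embedding given by $L_\alpha$, which pass through $0$ and together meet this variety in a finite set. Dividing their equations by a linear form which is nonzero at $0$ gives functions $f_1,\dots,f_{d'}$ on $A'$.

By the choice of $L$, the functions $f_i\circ\rho$ are quotients of sections of $L$ with a common denominator $s_0$ such that $s_0(0)\ne0$. Since $L$ is very ample, there are further quotients $v_1,\dots,v_r$ with denominator $s_0$ whose differentials at $0$ are independent along $A_\alpha$. Write
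$$u=(f_1\circ\rho,\dots,f_{d'}\circ\rho,v_1,\dots,v_r).$$

*The auxiliary function.* For positive integers $D$ and $M$, consider the formal expressions
$$S(P,y)=\sum_{|\mathbf i|\le D}a_{\mathbf i}(P)\,u(y)^{\mathbf i},\qquad a_{\mathbf i}\in H^0(X,L^M).$$
They form a vector space of dimension $\gg M^dD^{d+1}$.

Let $I$ be the ideal of the diagonal of $X\times X$, and let $\Delta_M$ be the subscheme defined by $I^M$. The map $(P,Q)\mapsto n(P-Q)$ sends the diagonal to $0$, where $u$ is regular. So $S(P,n(P-Q))$ is a global section of $\mathrm{pr}_1^*L^M$ on $\Delta_M$. The space of such sections has dimension at most
$$\sum_{j<M}h^0(X,L^M\otimes I^j/I^{j+1})\ll M^{2d}.\tag{5}$$

To verify (5), let $E$ be the exceptional divisor of the blow-up of the diagonal. It has dimension $2d-1$. The bundle $\mathcal O_E(1)$ is generated by global sections, because $I/I^2=\Omega_X$ is a quotient of the trivial bundle $\Omega_A|_X$. For all but finitely many $j$, the direct image of $\mathcal O_E(j)$ is $I^j/I^{j+1}$. The corresponding term in (5) is then
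$$h^0(E,L^M\otimes\mathcal O_E(j))\le h^0\bigl(E,(L\otimes\mathcal O_E(1))^M\bigr)\ll M^{2d-1}.$$
The remaining terms are $O(M^d)$. This proves (5).

Now take $D=CT^d$ and $M=5TD\deg X$, where $C$ is a large integer constant. Then $D^{d+1}/M^d=C/(5\deg X)^d$ is large, so some nonzero expression $S$ vanishes on $\Delta_M$. We have $M\ll T^{d+1}$, so we may assume
$$2TM\deg X<n^2.\tag{6}$$

*Vanishing on the graph.* Consider the section
$$G(P)=s_0(nP-b)^D\,S(P,nP-b)$$
of a line bundle on $X$ numerically equivalent to $(M+Dn^2)L$. For $Q\in Z$ we have $n(P-Q)=nP-b$. Restricting to $X\times\{Q\}$ therefore shows that $G$ vanishes to order at least $M$ at $Q$. If $G\ne0$, Lemma 1 applied to its divisor, together with (4) and (6), gives
$$\frac{Mn^{2d}}{2T}\le(M+Dn^2)n^{2d-2}\deg X\le2Dn^{2d}\deg X.$$
This contradicts the choice of $M$. Hence $G=0$.

*Nonvanishing along $A_\alpha$.* Suppose that $S(P,nP-b+y)$ vanishes identically on $X\times A_\alpha$. Write
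$$S=\sum_{\mathbf j}S_{\mathbf j}(P,f\circ\rho)\,v^{\mathbf j}.$$
The differentials of the $v_j$ are independent along $A_\alpha$ at $0\in nX-b$, and hence at the generic point $n\eta-b$ of that variety. Thus the $v_j$ are algebraically independent over $k(X)$ on the coset $n\eta-b+A_\alpha$, while $f\circ\rho$ is constant on this coset. It follows that
$$S_{\mathbf j}(P,t_1,\dots,t_{d'})=0\quad\text{for every }\mathbf j,\qquad\text{where } t_i=f_i(\rho(nP-b)).$$

Choose a nonzero $S_{\mathbf j}$. Let $a\in H^0(X,L^M)$ be the nonzero coefficient of one of its monomials of least total degree. Near a point $Q\in Z$, the common zero set of the $t_i$ is the fibre of $\rho|_X$ through $Q$, which has codimension $d'$. So the $t_i$ form a regular sequence in the regular local ring $\mathcal O_{X,Q}$. The associated graded ring of the ideal $(t_1,\dots,t_{d'})$ is therefore a polynomial ring over $\mathcal O_{X,Q}/(t_1,\dots,t_{d'})$.

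The relation $S_{\mathbf j}(P,t)=0$ now forces $a(Q)=0$. Thus $a$ vanishes on $Z$, and Lemma 1 gives $\#Z\le Mn^{2d-2}\deg X$. This contradicts (4) and (6).

We have shown that the section $s_0(y-b)^DS(P,y-b)$ on $X\times A$ vanishes on $\Gamma_n$ but not on $\Gamma_n+A_\alpha$. Let $W$ be a component of its divisor containing $\Gamma_n$. Then $\deg W\ll M+D\ll T^{d+1}$, and Theorem 1 completes the proof. $\diamondsuit$

## 4. Abelian varieties over finite fields

For $\alpha=\sqrt q$, the conclusion of Theorem 2 holds for arbitrarily large integers with $T$ fixed, for example for $n=\alpha^l-1$. For the other roots we compare the expansion of $n$ with its complex conjugate. A comparison of conjugates of Frobenius by means of transcendence theory also appears in [SV, Theorem 2], where it isolates the case of multiplicative rank one. The argument with gaps below follows Stewart's treatment of digits in two bases [St].

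We use the following theorem of Baker [Ba]. Fix a number field in $\mathbf C$ and nonzero elements $\gamma_1,\gamma_2$ of it. For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. If $\gamma$ is a nonzero element of the field and $b_1,b_2$ are integers of absolute value at most $B$, then the linear form in principal logarithms
$$\Lambda=b_1\log\gamma_1+b_2\log\gamma_2-\log\gamma$$
is either zero or satisfies $\log|\Lambda|\ge-\varepsilon B-C_\varepsilon(1+\operatorname{ht}\gamma)$.

Take $\gamma_1=\theta=\alpha/\bar\alpha$ and $\gamma_2=-1$. After enlarging $C_\varepsilon$, we obtain
$$\log|\theta^l\beta-1|\ge-\varepsilon l-C_\varepsilon(1+\operatorname{ht}\beta)\tag{7}$$
whenever $l\ge0$, $\beta\in\mathbf Q(\alpha)$, $|\beta|=1$ and $\theta^l\beta\ne1$.

**Lemma 4.** *Let $\alpha\ne\sqrt q$ be a root of $\Phi$, and let $N\ge1$. Suppose that a positive integer $n$ is a sum of at most $g+1$ terms $c_i\alpha^{l_i}$, with integers $l_i\ge0$ and with $c_i\in\mathbf Q(\alpha)$ of height at most $N$. Then $\log n\ll N$.*

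*Proof:* Discard vanishing subsums until none remain, and order the $s$ surviving terms so that $l=l_1\ge\dots\ge l_s$. Since $\log n\ll l+N$, it suffices to prove $l\ll N$.

Put $t_i=l-l_i$ for $i\le s$, and put $t_{s+1}=l$. For $1\le i\le s$, the number
$$a_i=\sum_{j\le i}c_j\alpha^{-t_j}$$
is nonzero and has height $O(N+t_i)$. Moreover,
$$|n-a_i\alpha^l|\le e^{O(N)}|\alpha|^{l-t_{i+1}}.$$
Since $n$ is real, the same inequality holds with $\bar a_i\bar\alpha^l$ in place of $a_i\alpha^l$. Subtracting, and using Liouville's inequality $|a_i|\ge e^{-O(N+t_i)}$, we obtain
$$\left|\theta^l\,a_i/\bar a_i-1\right|\le e^{O(N+t_i)}|\alpha|^{-t_{i+1}}.$$

If the left side vanishes, then $l\operatorname{ht}(\theta)\ll N+t_i$. Since $\theta$ is not a root of unity, this gives $t_{i+1}\le l\ll N+t_i$. Otherwise we apply (7), noting that $\mathbf Q(\alpha)$ is stable under complex conjugation. In either case, for every $\varepsilon>0$,
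$$t_{i+1}\le\varepsilon l+O_\varepsilon(N+t_i).$$

Suppose that $l/N\to\infty$ along some sequence of examples. We may take $s$ constant. Starting from $t_1=0$, the last inequality shows inductively that $t_i/l\to0$ for all $i\le s+1$. This contradicts $t_{s+1}=l$. $\diamondsuit$

**Theorem 3.** *Let $X$ be any subvariety of dimension $d$ of an abelian variety $A$ over $\bar{\mathbf F}_p$. If $X$ is not special, there are $C,\delta>0$ such that*
$$\#\{Q\in X(\bar{\mathbf F}_p):nQ=b\}\le Cn^{2d-\delta}$$
*for all $n\ge1$ and all $b\in A(\bar{\mathbf F}_p)$. If $X$ is special, there is $c>0$ such that $X\cap A[n]$ has at least $cn^{2d}$ points for infinitely many $n$.*

*Proof:* Suppose that $X$ is not special, and make the reductions of Section 1. There is a root $\alpha\ne\sqrt q$ with $X+A_\alpha\ne X$. Otherwise $H_X$ would contain every such $A_\alpha$, and $A/H_X$ would be supersingular.

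If $Z=Z_n(X,b)$ is nonempty, put $T=\max(2,\lceil n^{2d}/\#Z\rceil)$. Theorem 2 and Lemma 4 give $T\ge n^\delta$ for a constant $\delta>0$. By Lemma 1, $T\ll n^{2d}/\#Z$. This proves the upper bound.

Now suppose that $X$ is special. Write $Y=X/H_X\subset y+A_0$, with $A_0$ supersingular, and let $t$ be the order of $y$. Choose a square $q$ such that $A_0$ and $Y-y$ are defined over $\mathbf F_q$ and the Frobenius of $A_0$ is multiplication by $\sqrt q$. For $n_l=q^{l/2}-1$ we then have $A_0(\mathbf F_{q^l})=A_0[n_l]$. By the Lang–Weil estimate, for large $l$ the variety $Y$ has $\gg n_l^{2\dim Y}$ points killed by $tn_l$.

Since $H_X$ is divisible, each of these lifts to a point of $X$ killed by $tn_l$. We can add to each lift any of the $n_l^{2\dim H_X}$ points of $H_X[n_l]$. Hence $X\cap A[tn_l]$ has $\gg n_l^{2d}$ points. $\diamondsuit$

## 5. Curves

A curve of genus at least two generates its Jacobian and has finite stabilizer in it. By Theorem 3, such a curve contains $\gg n^2$ points killed by $n$, for infinitely many $n$, if and only if it is supersingular.

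We turn to Silverman's problem. Let $C$ be a smooth projective curve, let $E_1,E_2$ be elliptic curves over $k$, and let $P_i:C\to E_i$ be nonconstant morphisms. We call $P_1,P_2$ *independent* if the image of $(P_1,P_2)$ is not a translate of an elliptic curve. The associated divisibility sequences are the divisors $D_{nP_i}=(nP_i)^*(0)$ on $C$. The gcd of two effective divisors is their pointwise minimum.

**Theorem 4.** *Let $P_1,P_2$ be independent. If at least one of $E_1,E_2$ is ordinary, there is $\delta>0$ such that*
$$\deg\gcd(D_{nP_1},D_{nP_2})=O(n^{2-\delta})$$
*for $n$ prime to $p$. If both are supersingular, this degree is at least a positive constant times $n^2$ for infinitely many $n$ prime to $p$.*

*Proof:* The image $X$ of $C$ in $A=E_1\times E_2$ has finite stabilizer and lies in no translate of a proper abelian subvariety. So it is special exactly when both $E_i$ are supersingular.

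For $p\nmid n$ the map $[n]$ is étale. Hence the multiplicity of $D_{nP_1}$ at a point of its support is the ramification index of $P_1$ there, and
$$\#Z_n(X,0)\le\deg\gcd(D_{nP_1},D_{nP_2})\le\deg(P_1)\,\#Z_n(X,0).$$
Now apply Theorem 3. In the supersingular case we may take $y=0$ in its proof, so the integers constructed there are prime to $p$. $\diamondsuit$

An elliptic curve over $k(C)$ with constant $j$-invariant becomes constant on a finite cover of $C$. Away from finitely many places, passing to the cover pulls back the divisors $D_{nP}$. At any fixed place the multiplicity of $D_{nP}$ is bounded for $p\nmid n$, since multiplication by an integer prime to $p$ preserves valuations in the formal group. Thus Theorem 4 also covers the twisted curves considered in [Si].

## 6. Abelian varieties over larger fields

The definition of a special subvariety makes sense over any algebraically closed field of characteristic $p$, and the upper bound extends by specialization.

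**Theorem 5.** *Let $\Omega$ be an algebraically closed field of characteristic $p$, and let $X$ be a subvariety of dimension $d$ of an abelian variety $A$ over $\Omega$. If $X$ is not special, there are $C,\delta>0$ such that*
$$\#\{Q\in X(\Omega):nQ=b\}\le Cn^{2d-\delta}$$
*for all $b\in A(\Omega)$ and all $n$ prime to $p$.*

*Proof:* We may assume that $X$ contains $0$ and generates $A$. Then $A/H_X$ is not supersingular, and $Y=X/H_X$ has finite stabilizer.

Spread out $A$, $H_X$, $X$ and $Y$ over a finitely generated $\bar{\mathbf F}_p$-subalgebra $\mathcal R\subset\Omega$, with $A$ and $H_X$ extending to abelian schemes and $X$ remaining the preimage of $Y$. After localizing $\mathcal R$, the geometric fibres of $X$ are varieties of dimension $d$ which generate those of $A$, and the fibres of $Y$ have finite stabilizer. We may also assume that the Newton polygon of $A/H_X$ is constant [K, §2.3]. The fibre $X_s$ at a closed point $s$ is then not special.

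Extend $s:\mathcal R\to\bar{\mathbf F}_p$ to a place of $\Omega$ with residue field $\bar{\mathbf F}_p$. Reduction at this place is a homomorphism $A(\Omega)\to A_s(\bar{\mathbf F}_p)$ which maps $X(\Omega)$ into $X_s$. It is injective on every coset of $A[n]$ for $p\nmid n$. The result follows from Theorem 3 applied to $X_s$. $\diamondsuit$

## References

[AV] D. Abramovich and J. F. Voloch, *Toward a proof of the Mordell–Lang conjecture in characteristic $p$*, Internat. Math. Res. Notices (1992), 103–115.

[Ba] A. Baker, *A sharpening of the bounds for linear forms in logarithms II*, Acta Arith. **24** (1973), 33–36.

[BM] J. Bell and R. Moosa, *$F$-sets and finite automata*, J. Théor. Nombres Bordeaux **31** (2019), 101–130.

[Bo] J. Boxall, *Sous-variétés algébriques de variétés semi-abéliennes sur un corps fini*, in Number Theory (Paris, 1992–1993), LMS Lecture Note Ser. 215, Cambridge Univ. Press, 1995, 69–80.

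[CZ] P. Corvaja and U. Zannier, *Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields*, J. Eur. Math. Soc. **15** (2013), 1927–1942.

[DM] H. Derksen and D. Masser, *Linear equations over multiplicative groups, recurrences, and mixing I*, Proc. London Math. Soc. **104** (2012), 1045–1083.

[GV] A. Garcia and J. F. Voloch, *Fermat curves over finite fields*, J. Number Theory **30** (1988), 345–356.

[HK] D. R. Heath-Brown and S. Konyagin, *New bounds for Gauss sums derived from $k$th powers, and for Heilbronn's exponential sum*, Quart. J. Math. **51** (2000), 221–235.

[K] N. M. Katz, *Slope filtration of $F$-crystals*, Astérisque **63** (1979), 113–163.

[La] R. Lazarsfeld, Positivity in Algebraic Geometry I, Springer, Berlin, 2004.

[MS] R. Moosa and T. Scanlon, *$F$-structures and integral points on semiabelian varieties over finite fields*, Amer. J. Math. **126** (2004), 473–522.

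[R] M. Raynaud, *Sous-variétés d'une variété abélienne et points de torsion*, in Arithmetic and Geometry I, Progr. Math. 35, Birkhäuser, 1983, 327–352.

[SV] T. Scanlon and J. F. Voloch, *Difference subgroups of commutative algebraic groups over finite fields*, arXiv preprint, 1998.

[Si] J. H. Silverman, *Common divisors of elliptic divisibility sequences over function fields*, Manuscripta Math. **114** (2004), 431–446.

[St] C. L. Stewart, *On the representation of an integer in two different bases*, J. Reine Angew. Math. **319** (1980), 63–72.
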